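\documentclass[journal,onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{algorithm}{Algorithm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eo}{\epsilon_0}

\begin{document}

\title{Nearly optimal hardness of bounding the minimum distance of LDPC codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how well the minimum distance of a given LDPC code of length $N$ can be bounded in polynomial time, and prove three results. First, for every $\epsilon>0$ it is NP-hard to distinguish distance at most $N^{\epsilon}$ from distance at least $(1/2-\epsilon)N$, even when all rows and columns of the parity-check matrix have weight at most three. Second, under randomized reductions, it is NP-hard to distinguish distance at most $N^{\epsilon}$ from linear distance for $(j,k)$-regular codes, for all $3\le j<k$. At design rates of at least $1/5$, the linear distance can be taken arbitrarily close to Gallager's bound for a random code of the same degrees. Third, unless NP has subexponential-time algorithms, $N^{\epsilon}$ can be replaced by $2^{O((\log\log N)^2)}$ in both statements. This is close to the best possible, since codewords of weight $O(\log N)$ can be found in polynomial time. The proofs do not use the PCP theorem or any earlier hardness of approximation result.
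\end{abstract}

\section{Introduction}

Gallager~\cite{Gal} showed that a typical $(j,k)$-regular LDPC code with $j\ge3$ has minimum distance linear in its length $N$. For the $(3,6)$ ensemble his bound is about $0.0227N$. A designer, however, works with one particular code and needs a guarantee for that code. Tanner~\cite{Tan81,Tan01} obtained such guarantees from the girth and the spectrum of the graph. Feldman, Wainwright and Karger~\cite{FWK} obtained one from linear programming (LP), through the fractional distance. Burshtein and Goldenberg~\cite{BG} gave an LP bound that is computable in time $O(N^2)$, and strengthened it by merging check nodes and by fixing the local codewords on pairs of checks.

These bounds can be far from the truth. For example, the fractional distance of regular codes is sublinear~\cite{KV}. It is therefore natural to ask whether some better efficient procedure returns a linear lower bound, or at least a fixed power of $N$, whenever the true distance is linear.

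For unrestricted linear codes much is known. Computing the distance is NP-hard~\cite{Var}, and so is approximating it within any constant~\cite{DMS,CW}. In 2026, a polynomial hardness factor for the nearest codeword problem was found by OpenAI and raised to $N^{1-\epsilon}$ by Song; see~\cite{Gao,HS} for accounts. Hair and Sahai~\cite{HS} then proved that the minimum distance is NP-hard to approximate within $N^{1-\epsilon}$. Their theorem does not bound the degrees of the Tanner graph and does not assert that the good instances have linear distance. For $(j,k)$-regular codes, Jia et al.~\cite{Jia} proved that the exact problem is NP-complete.

We answer the question above in the negative, in three steps. First, we prove that distance $N^\epsilon$ is NP-hard to distinguish from distance almost $N/2$ when all degrees are at most three. Second, we transfer this to $(j,k)$-regular codes, with good instances that reach Gallager's bound. In particular, unless ${\rm NP}={\rm ZPP}$, every valid polynomial-time lower bound is at most $N^\epsilon$ on infinitely many $(3,6)$-regular codes whose distance exceeds $0.022N$. Third, if NP has no subexponential-time algorithms, we reduce the weight of the hidden codeword to $2^{O((\log\log N)^2)}$. The resulting hardness factor, $N/2^{O((\log\log N)^2)}$, is stronger than that of~\cite{HS}, and it holds for a much smaller class of codes.

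Our starting point is taken from earlier work. We represent a codeword by tables that are tied together by projections, as in the super-assignments of~\cite{DKRS}. From Hair and Sahai~\cite{HS} we take the idea of making the projections nearly injective on small sets, and of following unique matches among planes, lines and points. If only the weight $N^\epsilon$ were wanted, tensor powers of their codes could replace Sections~\ref{sec:net}--\ref{sec:mem} below. We add three ingredients. One is an exact simulation of a large table by smaller ones, which can be iterated with no accumulation of error. Another is a single additive register that is shared by all levels of the iteration, and which makes the block length nearly equal to the distance. The last is an embedding of sparse codes into regular codes that does not lower Gallager's distance.

Section~\ref{sec:prelim} states the results and the known tools. Section~\ref{sec:net} introduces networks of tables, Section~\ref{sec:grid} proves a local-to-global property, and Section~\ref{sec:mem} uses it to shrink the tables. Codes of degree three are constructed in Section~\ref{sec:three} and regular codes in Section~\ref{sec:reg}. Section~\ref{sec:concl} concludes.

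\section{Main results and preliminaries}\label{sec:prelim}

All codes are binary. We write $|x|$ for Hamming weight and $d$ for minimum distance, with $d=\infty$ for the zero code. The symbol $\log$ denotes the base $2$ logarithm. Entropies, including the binary entropy function $h$, are in nats.

\subsection{Main results}

For $3\le j<k$ and $0\le\omega\le1/2$, the growth rate of the average weight spectrum of the $(j,k)$-regular ensemble is~\cite{Gal}
\begin{equation}\label{eq:gal}
\Psi(\omega)=\frac jk\max H(x)-(j-1)h(\omega).
\end{equation}
The maximum is over random words $x\in\{0,1\}^k$ of even weight with ${\rm E}|x|=k\omega$. The function $\Psi$ is continuous and is negative for small $\omega>0$. Its first positive zero, $\delta_{j,k}$, is Gallager's bound. It is at most the Gilbert--Varshamov distance for the design rate $1-j/k$. Hence $\delta_{j,k}<1/4$ whenever the design rate is at least $1/5$.

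The size $n$ of a 3-CNF formula is its number of variables plus its number of clauses.

\begin{theorem}\label{th:det}
Fix $\delta<1/2$. There are constants $c,R_0$ and a deterministic algorithm with the following properties. Given a 3-CNF formula of size $n$ and an integer $R\ge R_0$, it outputs, in time polynomial in $n$ and $2^R$, a parity-check matrix with at most three ones in every row and column. With
\[
Q=n^c\,2^{c\log^2R},
\]
the block length satisfies $2^R\le N\le2^RQ$. If the formula is satisfiable then $d\le Q$. Otherwise $d\ge\delta N$.
\end{theorem}

\begin{theorem}\label{th:reg}
Fix $3\le j<k$ and $0<\delta<\min(\delta_{j,k},1/4)$. The conclusions of Theorem~\ref{th:det} hold for a randomized algorithm that outputs a $(j,k)$-regular Tanner graph without parallel edges. The time bound holds in expectation. If the formula is satisfiable then always $d\le Q$. Otherwise $d\ge\delta N$ with probability at least $2/3$.
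\end{theorem}

\begin{corollary}\label{cor}
Consider the codes and the constant $\delta>0$ of either theorem. In the case of Theorem~\ref{th:reg}, reductions and algorithms are randomized.
\begin{enumerate}
\item For every $\epsilon\in(0,1)$ it is NP-hard to distinguish $d\le N^\epsilon$ from $d\ge\delta N$.
\item Suppose that for some $\beta>0$, 3SAT cannot be solved in time $2^{O(n^\beta)}$. Then there is a constant $C$ such that no polynomial-time algorithm distinguishes $d\le2^{C(\log\log N)^2}$ from $d\ge\delta N$.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
For the first part take $R=\lceil\frac{c+1}{\epsilon}\log n\rceil$. The reduction is polynomial, and $Q\le n^{c+1}\le N^\epsilon$ for large $n$. For the second part take $R=\lceil n^\beta\rceil$. The reduction takes time $2^{O(n^\beta)}$. Since $\log\log N\ge\log R\ge\beta\log n$, we have $Q\le 2^{O((\log\log N)^2)}$.
\end{IEEEproof}

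Throughout, $R$ is larger than a suitable constant. A quantity is called \emph{small} if it is at most $n^{O(1)}2^{O(\log^2R)}$. A product of boundedly many small quantities is small.

\subsection{Maps of small bias}

A map $\psi:V\to\F_2^r$ has \emph{bias} at most $\lambda$ if $|{\rm E}_v(-1)^{\langle u,\psi(v)\rangle}|\le\lambda$ for all $u\ne0$. For such a map and $X,Y\subseteq\F_2^r$, the expander mixing lemma gives
\begin{equation}\label{eq:mix}
\left|\frac{\#\{(g,v):g\in X,\ g+\psi(v)\in Y\}}{|V|}-\frac{|X||Y|}{2^r}\right|\le\lambda\sqrt{|X||Y|}.
\end{equation}
We use the powering construction of~\cite{AGHP}. For $\alpha,x,y\in\F_{2^\mu}$ let
\begin{equation}\label{eq:aghp}
F_\alpha(x,y)=\big({\rm Tr}(\alpha x^iy)\big)_{0\le i<r}\in\F_2^r .
\end{equation}
Then $F_\alpha+F_{\alpha'}=F_{\alpha+\alpha'}$. For $\alpha\neq0$, the bias at $u$ is the probability that $\sum_iu_ix^i=0$, which is at most $r2^{-\mu}$. In particular, bias $\lambda$ is attained with $|V|=O(r^2/\lambda^2)$.

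\subsection{Lossless families}

A family of maps $(\pi_a)_{a\in A}$ with a common domain is \emph{$\epsilon$-lossless up to size $K$} if
\[
{\rm E}_a|\pi_a(S)|\ge(1-\epsilon)|S|\qquad\text{whenever }|S|\le K.
\]
The index $a$ is called the seed. The following facts are immediate for $K\ge2$ and $\epsilon<1/2$.
\begin{itemize}
\item On average over $a$, at least $(1-2\epsilon)|S|$ values have exactly one preimage in $S$.
\item Two distinct inputs have the same image for at most a fraction $2\epsilon$ of the seeds.
\item The property is preserved if the maps carry further coordinates along unchanged.
\end{itemize}
We use the condenser of Guruswami, Umans and Vadhan~\cite{GUV}, in the linear form due to Cheraghchi~\cite[Cor.~2.23]{Che}.

\begin{lemma}[\cite{GUV,Che}]\label{lem:guv}
Given integers $1\le\kappa\le m$ and $\epsilon\in(0,1/2)$, one can construct in time ${\rm poly}(m/\epsilon)$ a family of ${\rm poly}(m/\epsilon)$ linear maps $T_\beta:\F_2^m\to\F_2^{m'}$ that is $\epsilon$-lossless up to size $2^\kappa$, where $m'\le1.1\kappa+O(\log(m/\epsilon))$.
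\end{lemma}

The next lemma is a version of the counting with multiplicities in~\cite{HS}.

\begin{lemma}\label{lem:col}
If $(\pi_a)$ is $\epsilon$-lossless up to size $K$, then the maps $(v_1,\dots,v_r)\mapsto(\pi_a(v_1),\dots,\pi_a(v_r))$ are $r\epsilon$-lossless up to size $K$.
\end{lemma}

\begin{IEEEproof}
Consider a distribution on at most $K$ values, listed in order of decreasing probability. Call a value \emph{lost} under $a$ if an earlier value has the same image. Among the first $i$ values, at most $\epsilon i$ are lost on average. The distribution is a mixture of uniform distributions on such initial segments, so the average lost probability is at most $\epsilon$.

Let $(v_1,\dots,v_r)$ be uniform on $S$, and apply this to the law of each $v_i$ given $v_1,\dots,v_{i-1}$. With probability at least $1-r\epsilon$, no coordinate is lost. A tuple with no lost coordinate can be recovered from its image, one coordinate at a time. Such tuples therefore have distinct images.
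\end{IEEEproof}

From now on $\eo=2^{-10}$, and the word \emph{lossless}, without parameters, means $\eo$-lossless up to size $2^R$.

\section{Networks of tables}\label{sec:net}

Let $G=\F_2^R$ and $\ell=6\lceil\log R\rceil$. A \emph{state} with memory $s$ is a triple
\[
(g,w,v)\in G\times\F_2^\ell\times\F_2^s .
\]
We call $g$ the accumulator, $w$ the register and $v$ the memory. An \emph{instruction} has a fixed address $i$. It reads $(w,v_i)$, replaces this pair by an arbitrary function of it, and adds to $g$ an arbitrary function of the pair that it read. The accumulator is never read. An instruction has a description of length ${\rm poly}(R,\log s)$.

A \emph{table} on a finite set is a vector over $\F_2$ indexed by that set. Its image under a map $f$ is the table
\[
(f_*x)(u')=\sum_{u:\,f(u)=u'}x(u).
\]
A nonzero table of weight at most $2^R$ has a nonzero image under some member of any lossless family, because some value has exactly one preimage in its support.

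A \emph{network} is a directed multigraph, possibly with loops, that has an instruction on each edge. Its size is its number of nodes plus its number of edges. A \emph{solution} assigns to each node $\nu$ a table $x_\nu$ on the states, so that
\begin{equation}\label{eq:edge}
x_{\nu'}=f_*x_\nu\qquad\text{for each edge $\nu\to\nu'$ with instruction $f$.}
\end{equation}
The solutions form a linear code, and the weight of a solution is $\sum_\nu|x_\nu|$. A \emph{labeling} assigns to each node one state $u_\nu$, with $u_{\nu'}=f(u_\nu)$ on each edge. Its indicator tables form a solution whose weight is the number of nodes. A network is \emph{sound} if it has no nonzero solution of weight at most $2^{R-1}$.

We use three simple devices. A path through new nodes imposes~\eqref{eq:edge} for a composition of instructions. A loop that sets some bits to fixed values forces the table to be supported on states having these values. Finally, unused memory bits can be added without affecting soundness or the existence of a labeling.

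\begin{proposition}\label{prop:init}
From a formula of size $n$ one can construct a network of size $O(n)$ and memory $n$. It has a labeling if the formula is satisfiable, and it has no nonzero solution otherwise.
\end{proposition}

\begin{IEEEproof}
The memory holds an assignment. Take a node $\nu$ with a loop that sets $w$ to the binary representation of $1$. For each clause $C$, add a closed path from $\nu$, of at most three instructions, that computes $(g,w,v)\mapsto(g,C(v),v)$. A satisfying assignment gives a labeling.

Conversely, in a nonzero solution the table $x_\nu$ is nonzero and is supported on states with $w=1$. The map of each clause is injective on these states and fixes $x_\nu$. It therefore maps the support onto itself. So every $v$ in the support satisfies every clause.
\end{IEEEproof}

The tables of this network have more than $2^n$ entries. Our aim is to reduce the memory to $O(\log R)$ while keeping the network small.

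\section{A local-to-global property of sparse tables}\label{sec:grid}

Let $A$ be a set of $P$ seeds. A \emph{cell} is an element of $(A\cup\{*\})^3$. The cell $(*,*,*)$ is the whole, and cells with two, one or no stars are planes, lines and points. A plane has direction $i$ if its $i$-th coordinate is a seed.

A \emph{grid} assigns a finite set of labels to each cell, and a restriction map to each way of replacing a star by a seed. It must satisfy the following conditions.
\begin{enumerate}
\item[(G1)] The restriction maps commute.
\item[(G2)] For each cell and each of its stars, the $P$ restriction maps form a lossless family.
\item[(G3)] Let $B,C\subseteq A$ have size greater than $P/2$. Suppose that labels on the planes $(*,b,*)$, $b\in B$, and $(*,*,c)$, $c\in C$, agree on all lines $(*,b,c)$. Then they are restrictions of a single label of the whole.
\end{enumerate}

\begin{proposition}\label{prop:glue}
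Let a table $x_p$ be given on each plane $p$ of a grid, with $\sum_p|x_p|\le2^R$. Suppose that any two planes of different directions induce the same table on their common line. Then there is a table $z$ on the whole whose image on every plane $p$ is $x_p$, and $|z|\le\sum_p|x_p|$.
\end{proposition}

\begin{IEEEproof}
Suppose that some $x_p$ is nonzero. We shall find a label $u$ of the whole such that flipping the entry at the restriction of $u$ in every $x_p$ decreases $\sum_p|x_p|$. This operation preserves the hypotheses, so the claim follows by induction.

A \emph{token} is a plane $p$ together with a label in the support of $x_p$. Let $n_i$ be the number of tokens of direction $i$. A \emph{triangle} at a point $q$ consists of one token from each of the three planes through $q$, such that the three have the same label at $q$ and no other token of these planes has this label. Each token lies in at most one triangle at each point. Let $\Delta$ be the total number of triangles, so that $\Delta\le P^2n_i$ for all $i$.

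\emph{There are many triangles.} The three planes through $q$ induce the same table $x_q$. Put $W=\sum_q|x_q|$. Let $U_i$ count the pairs consisting of a point and a label there that has exactly one preimage among the tokens of the direction-$i$ plane through that point. Each such label is in the support of $x_q$. Applying (G2) twice gives
\[
(1-4\eo)P^2n_i\le U_i\le W\le P^2n_i .
\]
Thus $W-U_i\le4\eo W$. With $\eta=16\eo=1/64$, we obtain for each $i$
\begin{equation}\label{eq:tri}
\Delta\ge W-\sum_{i'=1}^3(W-U_{i'})\ge(1-12\eo)W\ge(1-\eta)P^2n_i .
\end{equation}
In particular, every $n_i$ is positive.

\emph{Partners are unique.} Call two tokens $\sigma,\tau$ partners if they lie in a common triangle, say at $q$. No other token of the plane of $\sigma$ has the same label as $\sigma$ on the common line of the two planes. This label is therefore in the support of the table on the line, so it has a preimage among the tokens of the plane of $\tau$. Every such preimage agrees with $\sigma$ at $q$, and hence equals $\tau$. It follows that partners agree on their common line, and that a token has at most one partner in each plane.

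\emph{Choosing a token.} Call tokens of directions 2 and 3 \emph{linked} if they lie together in more than $3P/4$ triangles. For a token $\tau$ in a plane $(*,b,*)$ and a seed $c$, let $D(\tau,c)\le P$ count the triangles containing $\tau$ at points of the line $(*,b,c)$. All of them contain the same token of direction 3. By~\eqref{eq:tri},
\[
\sum_{\tau,c}\big(P-D(\tau,c)\big)\le\eta P^2n_2 .
\]
If $D\le3P/4$ then $D\le3(P-D)$. Hence the number of triangles that contain a linked pair is at least
\[
\Delta-3\eta P^2n_2\ge(1-4\eta)P^2n_2\ge(1-4\eta)\Delta\ge(1-5\eta)P^2n_1 .
\]
Choose a token of direction 1 that lies in at least $(1-5\eta)P^2$ of these triangles. Let $E\subseteq A^2$ be the set of corresponding pairs $(b,c)$. Denote the partners of this token in the planes $(*,b,*)$ and $(*,*,c)$ by $\tau_b$ and $\rho_c$. Thus $\tau_b$ and $\rho_c$ are linked whenever $(b,c)\in E$.

\emph{Extending it.} Let $B$ and $C$ be the sets of rows and columns that contain at least $P/2$ elements of $E$. Each has size at least $(1-10\eta)P=27P/32$. Fix $b\in B$ and $c\in C$. Since $5\eta<1/4$, there are $b',c'$ with
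\[
(b,c'),\ (b',c'),\ (b',c)\in E .
\]
For more than $P/4$ seeds $a$, each of these three linked pairs forms a triangle with a token of the plane $(a,*,*)$. By uniqueness of the partners of $\rho_{c'}$ and $\tau_{b'}$, this is the same token for all three pairs. Therefore $\tau_b$ and $\rho_c$ agree at $(a,b,c)$ for more than $P/4$ seeds $a$. By (G2) they agree on the line $(*,b,c)$.

Now (G3) gives a label $u$ that restricts to all $\tau_b$, $b\in B$, and to all $\rho_c$, $c\in C$. Of the $3P$ entries that are flipped, at least $27P/16>3P/2$ were nonzero. The weight therefore decreases.
\end{IEEEproof}

\emph{Discussion.} The final step is a flipping argument in the manner of Sipser and Spielman~\cite{SS}, and the use of three directions goes back to tensor code testing~\cite{BS}. The hypothesis (G2) allows a constant error, but the conclusion is exact. This is what permits the iteration in the next section.

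\section{Reducing the memory of a network}\label{sec:mem}

\subsection{Simulating a table by its planes}

A \emph{scheme} for memory $s$, with plane length $s_1$, is a grid whose labels on the whole are the states with memory $s$. Its labels on planes and lines have the form $(g,w,y)$, where $y$ has $s_1$ bits on a plane and at most $s_1$ bits on a line. We require two more properties.
\begin{enumerate}
\item[(S1)] Each restriction from a plane to a line has the form
\[
(g,w,y)\mapsto\Big(g+\sum_iF_i(y^{(i)}),\,w,\,Ty\Big).
\]
Here $T$ is linear, the $y^{(i)}$ are disjoint groups of $\ell$ bits of $y$, and the sum may be empty.
\item[(S2)] For each instruction $f$ there is a set of planes of one direction whose restriction maps $\pi$ form a lossless family, and for each of them there is an instruction $f_\pi$ with $\pi\circ f=f_\pi\circ\pi$.
\end{enumerate}

\begin{proposition}\label{prop:sim}
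Given a network with memory $s$ and a scheme, one can construct a network with memory $s_1+\ell$ that is larger by a factor $O(P^2(s_1+\ell)^2)$. If the old network has a labeling, so does the new one. If the old network is sound, so is the new one.
\end{proposition}

\begin{IEEEproof}
Regard plane and line labels as states with memory $s_1+\ell$, by padding with zeros. Each map in (S1) is computed by $O((s_1+\ell)^2)$ instructions, as follows. Move $w$ into the $\ell$ spare bits. Copy each $y^{(i)}$ in turn into the register and add $F_i(y^{(i)})$ to $g$. Next, pad $T$ to a square matrix and apply it in place. By Gaussian elimination this takes $O(s_1^2)$ operations of the forms $y_i\leftarrow y_i+y_{i'}$ and $y_i\leftarrow0$. Finally, restore $w$ and clear the spare bits.

Replace each old node $\nu$ by one node for each plane and one for each line. Give each plane node loops that clear the spare bits. Join it to each of its $2P$ lines by a path that computes the restriction. Replace each old edge $\nu\to\nu'$, with instruction $f$, by one edge for each plane in (S2). This edge goes from the copy of the plane at $\nu$ to its copy at $\nu'$, and carries $f_\pi$. The size bound is clear. By (G1) and (S2), the restrictions of an old labeling extend to a new labeling.

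Suppose that the new network has a nonzero solution of weight at most $2^{R-1}$. The plane tables determine all the other tables, so one of them is nonzero. At each $\nu$ they satisfy the hypotheses of Proposition~\ref{prop:glue}. We obtain tables $z_\nu$, not all zero, of total weight at most $2^{R-1}$. For an old edge and each $\pi$ in (S2),
\[
\pi_*(f_*z_\nu+z_{\nu'})=(f_\pi)_*\pi_*z_\nu+\pi_*z_{\nu'}=0 .
\]
The table $f_*z_\nu+z_{\nu'}$ has weight at most $2^R$, so by losslessness it is zero. Thus $(z_\nu)$ is a nonzero solution of the old network, which is therefore not sound.
\end{IEEEproof}

We now give two schemes. Both can be constructed in time polynomial in $s$ and $R$.

\subsection{A scheme for large memory}

\begin{lemma}\label{lem:tensor}
If $s\ge R^{12}$ then, after padding the memory, there is a scheme with $P=s^{O(1)}$ and $s_1+\ell\le s^{0.9}$.
\end{lemma}

\begin{IEEEproof}
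Let $m=\lceil s^{1/3}\rceil$, and regard the memory as an element of $\F_2^m\otimes\F_2^m\otimes\F_2^m$. Take maps $T_\beta:\F_2^m\to\F_2^{m'}$ from Lemma~\ref{lem:guv} with $\kappa=R$ and $\epsilon=\eo/m^2$. Since $R\le m^{1/4}$, we have $m'+1\le m^{1/2}$.

A seed is a pair $a=(\beta,i)$ with $1\le i\le m$. For $y\in\F_2^m$, put
\[
M_ay=\big(T_\beta(y+y_ie_i),\,y_i\big),
\]
where $e_i$ is the $i$-th unit vector. Thus coordinate $i$ is kept and the others are condensed. Since $M_ay$ determines $T_\beta y$, the family $(M_{(\beta,i)})_\beta$ is $\eo/m^2$-lossless up to size $2^R$, for each fixed $i$.

Replacing a star by $a$ applies $M_a$ to the corresponding tensor factor, and leaves $g$ and $w$ unchanged. The label set of a cell uses the full tensor product of its three spaces. Conditions (G1) and (S1) are clear. A restriction applies $M_a$ to at most $m^2$ columns, so Lemma~\ref{lem:col} gives (G2). For an instruction with address $(i,i',i'')$, use the planes $((\beta,i),*,*)$, where only $\beta$ varies. They form a lossless family. They store the addressed bit separately, and nothing else in their labels depends on it. This gives (S2).

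For (G3), note first that $g$ and $w$ are common to all the given labels. Stack the maps $M_b$, $b\in B$, into a map $M_B$, and define $M_C$ similarly. Both are injective by losslessness. Let $M_B^-$ and $M_C^-$ be left inverses. Stack the given memory contents into tensors $Y$ and $Z$. Agreement on the lines says that
\[
(I\otimes I\otimes M_C)Y=(I\otimes M_B\otimes I)Z .
\]
Put $v=(I\otimes M_B^-\otimes I)Y$. Applying $M_B^-$ to this identity gives $(I\otimes I\otimes M_C)v=Z$. Applying $M_C^-$ to it then gives $Y=(I\otimes M_B\otimes I)v$, as required.

Finally, $s_1+\ell=(m'+1)m^2+\ell\le s^{0.9}$.
\end{IEEEproof}

\subsection{A scheme that uses the accumulator}

Once $s<R$, a set of $2^R$ states can contain every memory content, and no compression of the memory alone is lossless. The next lemma first moves information into the accumulator. It follows the pattern of the zig-zag construction of lossless expanders~\cite{CRVW}: a spectral step is followed by a condenser on a short string.

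\begin{lemma}\label{lem:acc}
Let $t\ge432$ be a multiple of $\ell$. There is a lossless family of $t^{O(1)}$ maps on $G\times\F_2^t$ of the form
\[
(g,v)\mapsto(g+\phi_\alpha(v),\,T_\beta v).
\]
Here $\phi_\alpha$ is a sum of functions of disjoint groups of $\ell$ bits, and $T_\beta$ is linear with at most $0.9t$ output bits. Two distinct vectors have the same image under at most a fraction $2^{-11}$ of the maps $T_\beta$.
\end{lemma}

\begin{IEEEproof}
Use~\eqref{eq:aghp} with $\mu=\ell/2$ and $r=R$, and let $\alpha$ range over a fixed set of $D=2^{12}$ field elements. Split $v$ into groups $v^{(i)}$ of $\ell$ bits, and put $\phi_\alpha(v)=\sum_iF_\alpha(v^{(i)})$. For $\alpha\ne\alpha'$, the bias of $F_\alpha+F_{\alpha'}$ is at most $R2^{-\ell/2}\le2^{-\ell/3}$. Biases multiply over the groups, so $\phi_\alpha+\phi_{\alpha'}$ has bias at most $2^{-t/3}$. Take $(T_\beta)$ from Lemma~\ref{lem:guv} with $\kappa=\lceil3t/4\rceil$ and $\epsilon=2^{-12}$. Since $t\ge\ell$ is large, the output has at most $0.9t$ bits.

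Let $|S|\le2^R$. Partition $S$ into classes according to the value of $g+\phi_\alpha(v)$. Call a class, and each of its elements, \emph{$\alpha$-heavy} if the class has more than $2^{3t/4}$ elements. The set $X_\alpha\subseteq G$ of values of the heavy classes has size at most $2^{-3t/4}|S|$. Apply~\eqref{eq:mix} to $X_\alpha$, $X_{\alpha'}$ and $\phi_\alpha+\phi_{\alpha'}$. The number of elements that are heavy for both $\alpha$ and $\alpha'$ is at most
\[
2^t\left(\frac{2^{-3t/2}|S|^2}{2^R}+2^{-t/3}2^{-3t/4}|S|\right)\le2\cdot2^{-t/12}|S| .
\]
So at most $D^22^{-t/12}|S|\le2^{-12}|S|$ elements are heavy for more than one $\alpha$. The average fraction of $\alpha$-heavy elements is therefore at most $2^{-12}+1/D$.

The elements of a class have distinct $v$. On a class that is not heavy, $T_\beta$ loses on average at most a fraction $2^{-12}$ of them. Different classes have disjoint images. The total loss is at most $3\cdot2^{-12}<\eo$.
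\end{IEEEproof}

\begin{lemma}\label{lem:block}
If $s\ge200\ell$ then, after padding the memory, there is a scheme with $P=s^{O(1)}$ and $s_1+\ell\le0.99s$.
\end{lemma}

\begin{IEEEproof}
Let $t$ be the least multiple of $\ell$ with $3t\ge s$. Write the memory as $(v_1,v_2,v_3)$, in blocks of $t$ bits. A seed is a pair $a=(\alpha,\beta)$ from Lemma~\ref{lem:acc}, and we write $\phi_a$ and $T_a$ for its two maps. Replacing the $i$-th star by $a$ adds $\phi_a(v_i)$ to $g$ and replaces $v_i$ by $T_av_i$.

These operations commute because $G$ is abelian. Lemma~\ref{lem:acc} gives (G2) and (S1). For an instruction whose address lies in block $i$, use all the planes of some other direction. They retain $w$ and $v_i$, and the instruction only adds to $g$, so (S2) holds.

For (G3), write the given labels as
\[
(g_b,w,v_1,y_b,v_3^b)\qquad\text{and}\qquad(g'_c,w,v_1,v_2^c,y'_c).
\]
Agreement on the lines makes $w$ and $v_1$ common to all of them, and it gives
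\[
y_b=T_bv_2^c,\qquad T_cv_3^b=y'_c,\qquad g_b+\phi_c(v_3^b)=g'_c+\phi_b(v_2^c).
\]
Any two of the vectors $v_2^c$ have the same image under all $T_b$, $b\in B$. Hence they are all equal to one vector $v_2$. Similarly, all the $v_3^b$ equal one vector $v_3$. The third equation now says that $g_b+\phi_b(v_2)=g'_c+\phi_c(v_3)$ for all $b$ and $c$. Call this common value $g$. Then $(g,w,v_1,v_2,v_3)$ is the required label.

Finally, $s_1+\ell\le2.9(s/3+\ell)+\ell\le0.99s$.
\end{IEEEproof}

\subsection{The reduction}

\begin{algorithm}\label{alg:main}
Given a formula and $R$:
\begin{enumerate}
\item Construct the network of Proposition~\ref{prop:init}.
\item While the memory is at least $R^{12}$, apply Proposition~\ref{prop:sim} with the scheme of Lemma~\ref{lem:tensor}.
\item While the memory is at least $200\ell$, apply Proposition~\ref{prop:sim} with the scheme of Lemma~\ref{lem:block}.
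\item Output the matrix $H_0$ of the equations~\eqref{eq:edge}.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{prop:sparse}
Algorithm~\ref{alg:main} runs in time ${\rm poly}(n,2^R)$. The matrix $H_0$ has at least $2^R$ columns, and at most $2^R$ times a small number of rows and columns. Its row and column weights are small. If the formula is satisfiable, its code has small distance. Otherwise the distance exceeds $2^{R-1}$.
\end{proposition}

\begin{IEEEproof}
A round that starts with memory $s$ multiplies the size by at most $s^{c_1}$, for an absolute constant $c_1$. In step 2 the successive memories are at most $n,n^{0.9},n^{0.81},\dots$, so the total factor is at most $n^{10c_1}$. Step 3 has $O(\log R)$ rounds, each costing at most $R^{12c_1}$. The final network is therefore small. Its tables have at most $2^{R+201\ell}=2^RR^{O(1)}$ entries.

A state has at most $2^{\ell+1}$ preimages under an instruction, which bounds the row weights. An entry of a table occurs in at most two equations for each edge at its node, which bounds the column weights. The statements about distance follow from Propositions~\ref{prop:init} and~\ref{prop:sim}.
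\end{IEEEproof}

\emph{Discussion.} A new round never enlarges the accumulator. The factor $2^R$ is thus paid once in the length, and never in the weight of a labeling. The final code is an abelian lift, and commuting expanding directions have been used in such lifts to build quantum codes~\cite{DLV}. Sharing one register among the levels of a recursion is reminiscent of catalytic computation~\cite{CM}.

\section{Codes with row and column weight three}\label{sec:three}

It remains to make the distance linear and the degrees constant. The first step is the amplification of Naor and Naor~\cite{NN}.

\begin{IEEEproof}[Proof of Theorem~\ref{th:det}]
Fix $\gamma>0$ with $1/2-2\gamma\ge\delta$. By adding variables that are forced to be zero, assume that $H_0$ has $2^r$ columns, indexed by $\F_2^r$. Put $\eta=2^{R-1-r}$. Both $r$ and $1/\eta$ are small. By~\eqref{eq:aghp}, there are maps $\psi:V\to\F_2^r$ of bias at most $\sqrt{\gamma\eta}$, and $\psi':V'\to\F_2^V$ of bias at most $\gamma$, with $|V|$ and $|V'|$ small. To the equations $H_0x=0$, add \emph{output} variables defined by
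\[
y_{g,v'}=\sum_{v\in V}\psi'(v')_v\,x_{g+\psi(v)},\qquad g\in\F_2^r,\ v'\in V' .
\]

Suppose that the support $X$ of $x$ has size at least $\eta2^r$. Let $Y$ be the set of $g$ for which $x_{g+\psi(v)}=0$ for all $v$. By~\eqref{eq:mix}, $|X||Y|\le\gamma\eta2^{2r}$, so $|Y|\le\gamma2^r$. For $g\notin Y$, at least a fraction $(1-\gamma)/2$ of the $y_{g,v'}$ equal one. Thus at least a fraction $1/2-\gamma$ of all the outputs equal one.

Split each equation of weight greater than three into equations of weight three, by introducing partial sums. Then replace each variable that occurs in more than three equations by a chain of copies, one for each occurrence, joined by equality checks. The resulting number $N'$ of variables is at most $2^R$ times a small number. Each output still occurs in only one equation, and there are at least $2^R$ outputs. Attach to every output a chain of $\lceil N'/(\gamma2^R)\rceil$ further copies. These copies make up at least a fraction $1/(1+\gamma)$ of the variables, and all degrees are at most three.

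Every new variable is a linear function of $x$, and each coordinate of $x$ influences a small number of them. A codeword of $H_0$ of small weight therefore extends to one of small weight. If the formula is unsatisfiable, every nonzero codeword has $|x|>2^{R-1}=\eta2^r$. Its relative weight is then at least $(1/2-\gamma)/(1+\gamma)\ge\delta$.
\end{IEEEproof}

\section{Regular codes at Gallager's distance}\label{sec:reg}

Fix $j,k,\delta$ as in Theorem~\ref{th:reg}. In this section, implied constants depend only on $j$ and $k$. We represent each bit of a given sparse code by a block of $L$ variables, and then merge the equality checks inside the blocks, at random, into checks of degree $k$. The difficulty is to show that this creates no light codewords.

\subsection{The block graph}

For $0\le\theta/2\le p\le1/2$, let $(X,X')$ be a symmetric pair of bits with $\Pr(X=1)=p$ and $\Pr(X\ne X')=\theta$. Define
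\[
f(p,\theta)=\frac j2H(X,X')-(j-1)h(p).
\]

\begin{lemma}\label{lem:graph}
There is $\chi=\chi(j)>0$ such that, for all large even $L$, there is a simple $j$-regular graph $\Gamma$ on $L$ vertices with these properties.
\begin{enumerate}
\item It is 3-edge-connected, and each set $S$ of at most $L/2$ vertices has at least $\chi|S|$ boundary edges.
\item It has three marked edges at mutual distance greater than $5/\chi$.
\item For $p\le1/2$, at most $L^5e^{Lf(p,\theta)}$ sets have $pL$ vertices and $\theta jL/2$ boundary edges.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
A random $j$-regular graph has the first property with probability tending to one~\cite{Bol,Wor}. The second property holds for large $L$ because the degree is bounded. In the configuration model, the expected number of sets in the third property is
\[
\binom L{pL}\binom{jL/2}{(p-\frac\theta2)\frac{jL}2,\ (1-p-\frac\theta2)\frac{jL}2,\ \theta\frac{jL}2}2^{\theta jL/2}\Big/\binom{jL}{pjL}\le(jL+1)e^{Lf(p,\theta)} .
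\]
There are $O(L^2)$ pairs $(p,\theta)$, and the configuration is simple with probability bounded away from zero. Markov's inequality completes the proof.
\end{IEEEproof}

The function $f$ is not concave. The next lemma shows that, even so, a light word gains nothing by treating different blocks differently. It reflects the uniqueness of the Bethe maximizer for the Ising model in a field (cf.~\cite{DM}).

\begin{lemma}\label{lem:conc}
Let $(p_i,\theta_i)$ be points in the domain of $f$, with average $(\bar p,\bar\theta)$. There is $p^*\in[\bar\theta/2,\bar p]$ such that $f(p^*,\bar\theta)$ is at least the average of the $f(p_i,\theta_i)$.
\end{lemma}

\begin{IEEEproof}
By mixing in an interior point with vanishing weight, we may assume that $(\bar p,\bar\theta)$ is interior. Let $p^*$ maximize $f(\cdot,\bar\theta)$ on $[\bar\theta/2,\bar p]$. The derivative is $+\infty$ at the left endpoint. Hence $p^*>\bar\theta/2$, and $\mu=\partial_pf(p^*,\bar\theta)$ satisfies $\mu\ge0$ and $\mu(\bar p-p^*)=0$. It therefore suffices to show that $f$ lies below its tangent plane at $(p^*,\bar\theta)$, and to average.

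Write $p_{11}=p-\theta/2$ and $p_{00}=1-p-\theta/2$. The function $f$ is strictly concave in $\theta$, and
\[
\partial_\theta f=\frac j2\ln\frac{2\sqrt{p_{00}p_{11}}}\theta .
\]
Let $\frac j2\ln\kappa$ be the value of this derivative at $(p^*,\bar\theta)$. Put $m(p)=\max_\theta\{f(p,\theta)-\frac j2\theta\ln\kappa\}$. At the maximizing $\theta$, the triple $(p_{11},\theta/2,p_{00})$ is proportional to $(\kappa e^{-r},1,\kappa e^r)$ for some $r\ge0$, and $p$ is a decreasing function of $r$. Moreover $m'(p)=\partial_pf=D(r)$, where
\[
D(r)=jr-(j-1)\ln\frac{1+\kappa e^r}{1+\kappa e^{-r}},\qquad
D'(r)=1-\frac{(j-1)(\kappa^2-1)}{1+\kappa^2+2\kappa\cosh r}.
\]
Thus $D(0)=0$, and $D$ is increasing if $\kappa\le1$ and convex if $\kappa>1$. The value $r^*>0$ that corresponds to $p^*$ has $D(r^*)=\mu\ge0$. In both cases, $D\le\mu$ on $[0,r^*]$ and $D\ge\mu$ on $[r^*,\infty)$. So $m(p)-\mu p$ is largest at $p^*$, which is the tangent inequality.
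\end{IEEEproof}

\subsection{The embedding}

Let $L$ be a large even constant divisible by $k$, and fix a graph $\Gamma$ as in Lemma~\ref{lem:graph}.

\begin{algorithm}\label{alg:emb}
Given an \emph{outer} code of length $N_1$, whose row and column weights are at most three:
\begin{enumerate}
\item Create one \emph{block} of $L$ variables for each outer bit, identified with the vertices of a copy of $\Gamma$. Create $LN_1$ further \emph{free} variables, each with $j$ sockets. Thus $N=2LN_1$.
\item For each outer check, of weight $r\in\{1,2,3\}$, create two \emph{special} checks. In each of its $r$ blocks take an unused marked edge, and connect one endpoint to each of the two checks. Complete both checks to degree $k$ with free variables, using no free variable twice in this step.
\item The remaining $m_1$ block edges and $m_2$ free sockets are called \emph{items}. Create $M$ \emph{ordinary} checks, so that there are $jN/k$ checks in all. Give each one a type $c\in\{0,1\}^k$ of even weight. The ones of $c$ are paired into \emph{double slots}, and its zeros are \emph{single slots}. Choose the types so that there are $m_1$ double slots, and so that the empirical law of $c$ is within $O(1/L)$ of uniform on the even-weight words.
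\item Match the edge items to the double slots, and the socket items to the single slots, uniformly and independently. An edge connects both of its endpoints to its check.
\end{enumerate}
\end{algorithm}

There are at most $3N_1$ outer checks. Hence
\begin{equation}\label{eq:counts}
\frac{m_1}N=\frac j4+O(1/L),\qquad\frac{m_2}N=\frac j2+O(1/L),\qquad\frac MN=\frac jk+O(1/L).
\end{equation}
A uniform type has $k/4$ double slots on average, so step 3 can be carried out. Since $2m_1+m_2=kM$, there are then exactly $m_2$ single slots. The resulting graph is $(j,k)$-regular.

A word that is constant on every block and zero on the free variables satisfies all the ordinary checks. It satisfies the special checks exactly when its block values form an outer codeword. We call the codewords obtained in this way \emph{outer words}.

\begin{proposition}\label{prop:emb}
For every $\zeta>0$, if $L$ and then $N_1$ are large enough, then with probability at least $1-\zeta$ every codeword of weight at most $\delta N$ is an outer word.
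\end{proposition}

\begin{IEEEproof}
Call a word \emph{reduced} if it has at most $L/2$ ones in each block. Complementing a block does not affect the ordinary checks. So a codeword of weight at most $\delta N$ that is not an outer word gives a nonzero reduced word $e$, of weight at most $\delta N$, that satisfies all the ordinary checks. We bound the expected number of such $e$.

An edge item is \emph{active} if $e$ differs at its endpoints. A socket item is active if $e$ is one at its variable. Each ordinary check must hold an even number of active items. Let $a_1$ and $a_2$ count the active items of the two kinds, and put $a=a_1+a_2$.

\emph{Few active items.} Split the support of $e$ into connected components inside the blocks, and regard each of its free variables as a component. Then $a$ is the sum of the numbers $a(S)$ of active items of the components $S$.

We claim that $a(S)\ge2$, with equality only if $S$ contains a neighbor of a special check. This is clear for a free variable. If $S$ lies in a block and $a(S)\le2$, then $S$ has at most five boundary edges. So $|S|\le5/\chi$, and $S$ meets at most one marked edge. The claim now follows from 3-edge-connectivity.

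A component in a block has $\chi|S|\le a(S)+3\le3a(S)$. At most $(ej)^s$ connected sets of size $s$ contain a given vertex. Hence there is $C_0=C_0(j)\ge1$ such that a given variable lies in at most $C_0^i$ possible components with $a(S)=i$. At most $3kN/L$ variables are neighbors of special checks. For $0<C_0z\le1/2$, the number of reduced words with $a$ active items is therefore at most
\[
z^{-a}\prod_S\big(1+z^{a(S)}\big)\le z^{-a}\exp\left(\frac{3kN}L(C_0z)^2+2N(C_0z)^3\right).
\]
Let $\Lambda$ be a large constant and take $z=\Lambda\sqrt{a/N}$. Assume that $L\ge6kC_0^2\Lambda^2$ and that $a\le\gamma_0N$, where $\gamma_0=(4C_0^3\Lambda^3)^{-2}$. Then $C_0z\le1/2$, and the argument of the exponential is at most $a$.

For a fixed word to satisfy the ordinary checks, $a$ must be even and the active items must lie in some set of $a/2$ checks. Since $m_1,m_2\ge N/2$ and $M\le N$, the probability of this is at most
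\[
\binom M{a/2}\left(\frac{ka}N\right)^a\le\left(\frac{2ek^2a}N\right)^{a/2}.
\]
The range $a\le\gamma_0N$ thus contributes at most $\sum_{a\ge2}(7k/\Lambda)^a$ to the expectation. Fix $\Lambda$ so that this is less than $\zeta/2$. Note that $\gamma_0$ does not depend on $L$.

\emph{Many active items.} Now let $a>\gamma_0N$. Let $\bar p$ and $q$ be the densities of $e$ on the block variables and on the free variables. Let $\theta$ be the fraction of all block edges on which $e$ differs. For an ordinary check, let $\sigma$ be the vector that indicates which slots hold active items. Fix $\bar p,q,\theta,a_1,a_2$ and the empirical law of $(c,\sigma)$ over the ordinary checks. There are $N^{O(1)}$ possibilities.

There are $L^{O(N_1)}$ ways to prescribe the weight and the boundary size in every block. By Lemmas~\ref{lem:graph} and~\ref{lem:conc}, the number of words with the given $\bar p,q,\theta$ is at most
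\[
\exp\left(\frac N2\big[f(p,\theta)+h(q)\big]+O\Big(\frac{N\log L}L\Big)\right)
\]
for some $p\in[\theta/2,\bar p]$. A fixed word produces the given empirical law with probability at most
\[
e^{MH(\sigma|c)}\Big/\binom{m_1}{a_1}\binom{m_2}{a_2}.
\]
We have $a_1/m_1=\theta+O(1/L)$ and $a_2/m_2=q+O(1/L)$. By~\eqref{eq:counts}, the expected number of words with these parameters is at most $N^{O(1)}\exp\big(N[\Phi+O(L^{-1}\log L)]\big)$, where
\begin{equation}\label{eq:Phi}
\Phi=\frac12f(p,\theta)+\frac12h(q)+\frac jkH(\sigma|c)-\frac j4h(\theta)-\frac j2h(q).
\end{equation}

Put $\omega=(p+q)/2$. The weight bound and the inequality $a\le jN(\theta/4+q/2)$ give $\gamma_0/j\le\omega\le\delta$. The vector $\sigma$ has even weight. Up to errors $O(1/L)$, the type $c$ is uniform on the even-weight words, and a check has on average $\theta k/4$ active double slots and $qk/2$ active single slots. The function $\Phi$ is continuous on a compact set of parameters. It is therefore enough to prove $\Phi<0$ when these relations hold exactly. For large $L$ the present range then contributes $e^{-\Omega(N)}$.

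Construct a random word $x\in\{0,1\}^k$ from $(c,\sigma)$ as follows. On a single slot, copy the bit of $\sigma$. On each double slot, independently, draw the pair $(X,X')$ with parameters $(p,\theta)$, conditioned on its sum being the bit of $\sigma$. Then $x$ has even weight, and
\[
H(x|c)=H(\sigma|c)+\frac k4\big(H(X,X')-h(\theta)\big).
\]
For a uniformly chosen position $i$, the bit $c_i$ is uniform. The bit $x_i$ has mean $p$ given $c_i=1$, and mean $q$ given $c_i=0$. In particular ${\rm E}|x|=k\omega$. Let $J=h(\omega)-\frac12(h(p)+h(q))\ge0$ be the mutual information of this averaged pair of bits. Substituting in~\eqref{eq:Phi} gives
\[
\Phi=\frac jk\big(H(x)-I(x;c)\big)-(j-1)\big(h(\omega)-J\big).
\]

Any $k-1$ coordinates of $c$ are independent. So $I(x;c)$ is at least the sum of $I(x_i;c_i)$ over any $k-1$ positions. Average over the omitted position, and use the convexity of mutual information in the channel. This gives $I(x;c)\ge(k-1)J$. By~\eqref{eq:gal},
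\[
\Phi\le\Psi(\omega)-\Big(1-\frac jk\Big)J\le\Psi(\omega)<0,
\]
because $0<\omega\le\delta<\delta_{j,k}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:reg}]
Take the outer code from Theorem~\ref{th:det}, with relative distance $2\delta<1/2$. Run Algorithm~\ref{alg:emb} until its output has no parallel edges.

A parallel edge arises only when two items that share a variable fall in the same check. There are at most $j^2N/2$ such pairs, and each falls in one check with probability at most $3k/N$. The number of these coincidences thus has mean $\mu\le2j^2k$. For fixed $r$, its $r$-th factorial moment is $\mu^r+O_r(1/N)$, since tuples of coincidences that share an item or a check contribute $O_r(1/N)$. By the usual Poisson approximation for the configuration model~\cite{Wor}, a trial succeeds with probability at least $e^{-2j^2k}-o(1)$. The expected number of trials is therefore bounded. Take $\zeta=e^{-2j^2k}/4$ in Proposition~\ref{prop:emb}. For large $R_0$, its conclusion holds for the accepted graph with probability at least $2/3$.

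An outer codeword of weight $w$ gives an outer word of weight $Lw$. If the formula is satisfiable, the distance is thus always small. Otherwise every nonzero outer word has weight at least $2\delta LN_1=\delta N$, and Proposition~\ref{prop:emb} excludes all other words below this weight.
\end{IEEEproof}

\emph{Discussion.} In a graph of bounded degree, a minimum-weight codeword has connected support, where two variables are adjacent if they share a check. All connected sets of size $O(\log N)$ can be listed in polynomial time. So the distance can be approximated within $O(N/\log N)$, and the weight in the second part of Corollary~\ref{cor} cannot be lowered to $O(\log N)$.

The corollary also applies to error floors. On a binary symmetric channel with fixed crossover probability $p<\delta/2$, maximum-likelihood decoding fails with probability at least $p^d$, and with probability $e^{-\Omega(N)}$ if $d\ge\delta N$. It is therefore equally hard to tell block error probability at least $2^{-N^\epsilon}$ from block error probability $2^{-\Omega(N)}$.

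\section{Conclusion}\label{sec:concl}

We have shown that, under standard complexity assumptions, no efficient method certifies a polynomially large distance for every good LDPC code. First, distances $N^\epsilon$ and $(1/2-\epsilon)N$ are NP-hard to distinguish at degree three. Second, the problem remains hard for regular codes, even when the good instances come arbitrarily close to Gallager's bound. Third, if NP has no subexponential-time algorithms, the hidden codeword can have weight $2^{O((\log\log N)^2)}$. These limits apply to the LP bounds of~\cite{FWK,BG} and to every polynomial-time refinement of them.

Two questions are left open. One is whether the hidden codeword can have polylogarithmic weight. The extra factor $\log\log N$ in the exponent arises in step 3 of Algorithm~\ref{alg:main}, where each of $O(\log R)$ rounds costs a power of $R$. The other concerns the average case. Our codes are specially constructed, and we do not show that certification is hard for a code drawn from Gallager's ensemble itself.

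\end{document}
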